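\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Dl}{\underline{\Delta}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Jet curvature and general type]{Quasi-negative jet curvature characterizes manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove two results. The first is that a compact K\"ahler manifold is of general type if and only if it carries a singular jet metric of negative jet curvature, with no restriction on where the metric degenerates. The second is that the curvature need only be nonpositive everywhere and negative over one open set. As a consequence, a compact K\"ahler manifold with a Finsler metric of quasi-negative holomorphic curvature has ample canonical bundle.

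Negatively curved jet metrics were developed by Green--Griffiths \cite{GG} and Demailly \cite{D1}, and Demailly \cite{D2} proved that they exist on every manifold of general type. To our knowledge the converse has been open. It follows from Campana--P\u aun \cite{CP} when the manifold is projective and the \emph{total} jet curvature is negative; see also Golota \cite{Go}. For \emph{nondegenerate} metrics it follows from the recent solution of Kobayashi's conjecture by OpenAI \cite{O} and Qin--Tian \cite{QT}. In general the metric may degenerate over every point of the manifold, and it is not known to provide either a jet differential or a bound on the derivative of holomorphic discs. Quasi-negative curvature was treated for K\"ahler metrics by Diverio--Trapani \cite{DT} and Wu--Yau \cite{WY}, and for Hermitian metrics on manifolds of Fujiki's class by Wan \cite{W}. Those proofs require the metric to be quadratic.

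We use the method of extremal discs and boundary-orthonormal frames from \cite{O}, as explained by Iwai \cite{I}. Bubbling is excluded by the Green energy of Li--Sun--Wang--Zhou \cite{LSWZ}. From \cite{DT,WY} we take the observation that the normalized twisted K\"ahler--Einstein volume forms give a definite mass to every open set. The new step is in Section~\ref{se:quasi}: a second variation on interior circles turns this mass into a definite portion of an extremal disc.

\section{Negative jet curvature}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and write $dd^c=\sqrt{-1}\,\partial\bar\partial$. Let $\pi:X_k\to X$ be the $k$-th stage of the Semple tower, with its subbundle $V_k\subset T_{X_k}$ and tautological line bundle $\cO_{X_k}(-1)$; see \cite[\S\S5--7]{D1}. A nonconstant holomorphic curve $f$ in $X$ has a lift $f_{[k]}$ tangent to $V_k$, and $f'_{[k-1]}$ is a holomorphic section of $f_{[k]}^*\cO_{X_k}(-1)$.

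A \emph{$k$-jet metric} is a singular metric $h$ on $\cO_{X_k}(-1)$, given locally by $|\cdot|^2e^{\phi}$ with $\phi$ quasi-plurisubharmonic and locally integrable. Fix a Hermitian metric on $X_k$ and consider the inequality of distributions
\begin{equation}\label{eq:curv}
 dd^c\phi\,(\xi)\ \ge\ (\kappa\circ\pi)\,|\xi|^2 \qquad\text{for all } \xi\in V_k,
\end{equation}
where $\kappa\ge0$ is a continuous function on $X$. Here and below $\alpha(\xi)=\sum\alpha_{i\bar j}\xi^i\bar\xi^j$ for a $(1,1)$ form $\alpha$. Following \cite[\S7]{D1}, $h$ has \emph{negative jet curvature} if \eqref{eq:curv} holds with a positive constant $\kappa$.

\begin{theorem}\label{th:neg}
A compact K\"ahler manifold is of general type if and only if it has a $k$-jet metric of negative jet curvature for some $k\ge1$.
\end{theorem}

We need four lemmas, all of which will be used again in Section~\ref{se:quasi}. The first records what we need to know about $h$.

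\begin{lemma}\label{le:jet}
Let $h$ satisfy \eqref{eq:curv}. For a nonconstant holomorphic map $f$ from a plane domain to $X$, put $N_f=|f'_{[k-1]}|_h^2$. After $\kappa$ is multiplied by a positive constant, the following hold.
\begin{enumerate}[\rm(a)]
\item $N_{f\circ g}=|g'|^2\,N_f\circ g$ for every change of variable $g$. If $f'(0)\ne0$, then $N_f(0)$ depends only on the $k$-jet of $f$ at $0$, and it is bounded on bounded sets of such jets.
\item For almost every $x\in X$ there is an $f$ with $f(0)=x$, $f'(0)\neq0$ and $N_f(0)>0$.
\item Either $N_f\equiv0$, or $\log N_f$ is subharmonic and
\[
 (\log N_f)_{z\bar z}\ \ge\ \kappa(f)\,\big(|f'|_\omega^2+N_f\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:jet}]
Part (b) holds because $\phi$ is finite almost everywhere.

For (c), note that $\log N_f$ is quasi-subharmonic or identically $-\infty$. Its Laplacian has no negative point masses, so it suffices to work near a point where $f'\ne0$. Choose coordinates with $f(z)=(z,0)$, and let $f^p(z)=(z,p(z))$, where $p$ is a $\C^{n-1}$-valued polynomial of degree at most $k$. Then $(z,p)\mapsto f^p_{[k]}(z)$ is a chart of $X_k$ in which $\partial_z\in V_k$. Convolve the inequality $\phi_{z\bar z}\ge\kappa|\partial_z|^2$ with a radial kernel and restrict it to $p=0$. Since $\phi$ is quasi-plurisubharmonic, the restrictions converge in $L^1_{\rm loc}$ to $\phi\circ f_{[k]}$. Thus $(\log N_f)_{z\bar z}\ge\kappa(f)|f_{[k]}'|^2$. As $\phi$ is locally bounded above, $|f'|^2_\omega+N_f\le C|f'_{[k]}|^2$, and (c) follows.

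In (a) only the boundedness needs proof. Regard a chart of $X$ as an open subset of $\mathbb P^n$, and replace $f$ by its Taylor polynomial $p$ of degree $k$. For jets in a bounded set, $p$ maps a fixed disc into a fixed compact part of the chart. By (c), $N_p$ is subharmonic, so $N_p(0)$ is at most a constant times the degree of the rational curve $p_{[k-1]}$ in the Semple tower of $\mathbb P^n$. This degree is bounded, by induction on the stage $j$. Indeed, $p_{[j]}^*\cO(1)$ has negative degree because $p'_{[j-1]}$ is a nonzero map $T_{\mathbb P^1}\to p_{[j]}^*\cO(-1)$, and $\cO(1)$ becomes ample after twisting by an ample bundle from stage $j-1$.
\end{proof}

Put $\theta=dd^c\log\omega^n$, and let $t_0$ be the infimum of the $t\ge0$ for which the class of $\beta=\theta+t\omega$ is big. For $t_0<t\le t_0+1$, by \cite[Theorem 6.1]{BEGZ} there is a $\beta$-plurisubharmonic function $u=u_t$ with minimal singularities such that
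\begin{equation*}
 (\beta+dd^cu)^n=e^{u}\omega^n,\qquad \int_Xe^u\omega^n=\vol(\beta), \tag*{$(\mathrm{MA})_t$}
\end{equation*}
the product being the non-pluripolar one. Since $dd^cu\ge-C\omega$, Green's formula gives
\begin{equation}\label{eq:L1}
 \int_X\big(\sup_Xu-u\big)\,\omega^n\le C
\end{equation}
with $C$ independent of $t$. By Jensen's inequality, $e^{\sup u}\le C\vol(\beta)$. The volume is continuous and is positive exactly on the open cone of big classes \cite{Bo}. Hence
\begin{equation}\label{eq:collapse}
 \text{if $X$ is not of general type, then }\ \sup_Xu_t\to-\infty\ \text{ as }t\downarrow t_0.
\end{equation}

As $u$ need not be smooth, we use a lower Laplacian. For a function $\Phi$ of $\tau\in\C^n$, finite at $0$, set
\[
 \Dl\Phi=\liminf_{\varepsilon\to0}\frac{n+1}{\varepsilon^2}\Big(\text{mean of $\Phi$ on $\{|\tau|<\varepsilon\}$}\ -\ \Phi(0)\Big).
\]
This operator is superadditive and is nonpositive at a local maximum. For $\Phi$ of class $C^2$ it equals $\Delta\Phi:=\sum\Phi_{\tau_i\bar\tau_i}(0)$.

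\begin{lemma}\label{le:MA}
\textup{(a)} Let $v$ be $\beta$-plurisubharmonic with minimal singularities, and suppose $(\beta+dd^cv)^n=Qe^u\omega^n$ with $Q>0$ continuous. Let $g$ be a biholomorphism from a neighborhood of $0\in\C^n$ into $X$. Put $x=g(0)$ and $\xi_i=\partial_ig(0)$, and assume $v(x)>-\infty$. Then
\[
 \Dl(v\circ g)+\sum_i\beta(\xi_i)\ \ge\ n\Big(Q(x)\,e^{u(x)}\,|\xi_1\wedge\dots\wedge\xi_n|^2_\omega\Big)^{1/n}.
\]

\textup{(b)} For each $t$ there are smooth functions $\varphi_j\ge u$, uniformly bounded above and converging to $u$ at every point, and Hermitian metrics $\gamma_j$, such that
\[
 \gamma_j^n=e^{\varphi_j}\omega^n,\qquad \tr_{\gamma_j}(\beta+dd^c\varphi_j)\le n.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:MA}]
(a) The function $v$ is locally bounded off a proper analytic set. For bounded plurisubharmonic functions, the arithmetic--geometric mean inequality between the Laplacian and the Monge--Amp\`ere density holds in the sense of measures \cite{GLZ}. Therefore the Euclidean trace of the positive current $g^*(\beta+dd^cv)$ is at least
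\[
 n\big((Qe^u)\circ g\cdot|\partial_1g\wedge\dots\wedge\partial_ng|^2_\omega\big)^{1/n}.
\]
The quotient defining $\Dl(v\circ g)$ is an average of the Laplacian of $v\circ g$ against a radial probability density. Radial averages of $u\circ g$ tend to $u(x)$, so (a) follows from Jensen's inequality.

(b) Identify $(1,1)$ forms with Hermitian matrices in $\omega$-unitary frames, and let
\[
 H_j(A)=\min\big\{\tfrac1n\tr(BA)\ :\ 0<B\le j\,\mathrm{Id},\ \det B=1\big\}.
\]
This operator is concave and uniformly elliptic, and $H_{j+1}\le H_j\le\frac1n\tr$. Fix $C_1$ with $ne^{C_1/n}>\max\tr_\omega\beta$, and consider the Bellman equation
\begin{equation}\label{eq:bell}
 H_j(\beta+dd^c\varphi_j)=e^{\varphi_j/n}+(\varphi_j-C_1)/j .
\end{equation}
The right side increases strictly from $-\infty$ to $+\infty$ with $\varphi_j$, so the maximum principle gives a $C^0$ bound. By the Evans--Krylov theory \cite[Chapter 17]{GT}, \eqref{eq:bell} has a $C^2$ solution: mollify $H_j$, use the continuity method from the Laplacian, and pass to the limit. The maximum principle also gives $\varphi_j<C_1$, and then $\varphi_{j+1}\le\varphi_j$.

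In particular $H_j(\beta+dd^c\varphi_j)<e^{\varphi_j/n}$. A partition of unity gives a smooth field $B>0$ with $\det B\ge1$ and $\tr B(\beta+dd^c\varphi_j)<ne^{\varphi_j/n}$. Since the right side is positive, we may divide $B$ by $(\det B)^{1/n}$. Then $\gamma_j=e^{\varphi_j/n}B^{-1}$ has the required volume form, and the trace inequality is strict. At a maximum point of $u-\varphi_j$, apply (a) with $v=u$ and a $\gamma_j$-orthonormal basis $\xi_i$. This gives $ne^{(u-\varphi_j)/n}\le n$ there, so $\varphi_j\ge u$ on $X$.

Let $\varphi_\infty\ge u$ be the decreasing limit. By \eqref{eq:bell},
\[
 \tr B(\beta+dd^c\varphi_\infty)\ge ne^{\varphi_\infty/n}
\]
as distributions, for every smooth $B>0$ with $\det B=1$. Hence $\beta+dd^c\varphi_\infty$ is a positive current, and its absolutely continuous part has top power at least $e^{\varphi_\infty}\omega^n$. The integral of this top power is at most $\vol(\beta)=\int e^u\omega^n$, by \cite{Bo}. So $\varphi_\infty=u$ almost everywhere. By \eqref{eq:bell} again, $\tr_\omega dd^c\varphi_j\ge nu-C$, and $u\in L^p$ for all $p<\infty$. Thus, locally, $u$ and all the $\varphi_j$ become $\omega$-subharmonic after one continuous function is added. It follows that $\varphi_\infty=u$ everywhere.

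Finally, replace $\varphi_j$ by a smooth function between $\varphi_j$ and $\varphi_j+1/j$ that is sufficiently close in $C^2$, and rescale $\gamma_j$.
\end{proof}

We turn to holomorphic discs $f:\D\to X$. Let $dA=\pi^{-1}dx\,dy$, let $M_r$ denote the mean over $|z|=r$, and let $G(z,\zeta)=\log|(1-z\bar\zeta)/(z-\zeta)|^2$. Define
\begin{gather*}
 T_f(\alpha,r)=\int_{|z|<r}\log\frac{r^2}{|z|^2}\,\alpha(f')\,dA,\qquad
 G_f(z)=\int_\D G(z,\zeta)\,|f'(\zeta)|^2_\omega\,dA(\zeta),\\
 A(f)=\int_\D|f'|_\omega^2\,dA,\qquad I(f)=\int_\D G_f\,|f'|_\omega^2\,dA .
\end{gather*}
We use the standard $\varepsilon$-regularity \cite[\S2]{LSWZ}: there are $\varepsilon_0,C>0$ such that $A(f)\le\varepsilon_0$ implies $|f'|^2_\omega\le CA(f)$ on $|z|\le1/2$.

Let $f_0$ be holomorphic near $\overline\D$, with $f_0'(0)\neq0$. Denote by $\cD(f_0)$ the set of discs $f$ with $A(f)+I(f)<\infty$ whose $k$-jet at $0$ is that of $f_0(\lambda z)$, for some $\lambda=\lambda(f)\in[\frac12,1]$. Call $\Psi:\cD(f_0)\to\mathbb R$ \emph{admissible} if
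\begin{itemize}
\item it is bounded below;
\item it is lower semicontinuous along locally uniformly convergent sequences of bounded area;
\item $\Psi(f(r\,\cdot))\le\Psi(f)+O(1-r)$ as $r\uparrow1$, for each $f$ with $\lambda(f)>\frac12$.
\end{itemize}
Put $m=k+1$.

\begin{lemma}\label{le:var}
Let $\Psi$ be admissible, let $\gamma$ be a Hermitian metric on $X$, and let $\eta>0$. There exist a disc $f\in\cD(f_0)$ and a holomorphic frame $e_1,\dots,e_n$ of $f^*T_X$, both continuous on $\overline\D$, with the frame $\gamma$-orthonormal on $\partial\D$, and a holomorphic family $F_\tau\in\cD(f_0)$, for $\tau$ near $0\in\C^n$, with $F_0=f$ and $\partial_{\tau_i}F_\tau|_{\tau=0}=z^me_i$, such that:
\begin{enumerate}[\rm(a)]
\item $\Psi(f)\le\Psi(f_0)+\eta$;
\item $\Psi(F_\tau)+E(\tau)$ has a minimum at $\tau=0$, for some $C^2$ function $E$ with $\Delta E\le\eta$;
\item for every smooth closed real $(1,1)$ form $\alpha$ and $0<r\le1$, the function $T_{F_\tau}(\alpha,r)$ is $C^2$ in $\tau$, and $\Delta T_{F_\tau}(\alpha,r)=M_r\sum_i\alpha(z^me_i)$.
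\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:var}]
Fix $K>2(\Psi(f_0)+1-\inf\Psi)$. For small $\varepsilon>0$ we minimize
\[
 \Psi+K(1-\lambda)+\varepsilon(A+I)
\]
on $\cD(f_0)$. Along a minimizing sequence $A$ and $I$ are bounded. Since $G$ is infinite on the diagonal, the area of small discs is uniformly small on compact subsets of $\D$. By $\varepsilon$-regularity a subsequence converges locally uniformly, and by Fatou's lemma the limit $f$ is a minimizer. Comparison with $f_0$ gives (a) and $\lambda(f)>\frac12$ when $\varepsilon$ is small. As $\varepsilon\to0$ the minimum tends to $\inf(\Psi+K(1-\lambda))$, so
\begin{equation}\label{eq:epsA}
 \varepsilon A(f)\to0 .
\end{equation}

Next compare $f$ with $f(r\,\cdot)$, as in \cite{O}. Green functions increase with the domain, so $I(f(r\,\cdot))\le I(f)$. Hence the area of $f$ on $r<|z|<1$ is $O(1-r)$. By $\varepsilon$-regularity $|f'|_\omega^2=O((1-|z|)^{-1})$. Summing over dyadic annuli gives $f\in W^{1,p}$ for $2<p<4$.

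We quote two facts about a holomorphic disc of class $W^{1,p}$, $p>2$. First, after lowering $p>2$ if necessary, $f^*T_X$ has a holomorphic $W^{1,p}$ frame $e_i$ that is $\gamma$-orthonormal on $\partial\D$ \cite[Lemma 4.1 and Proposition 4.2]{O}; see also \cite{I,LSWZ}. This is a factorization theorem for the boundary Gram matrix, and it does not require $\gamma$ to be K\"ahler. Second, the holomorphic $W^{1,p}$ discs form a complex Banach manifold, whose tangent space at $f$ consists of the holomorphic $W^{1,p}$ sections of $f^*T_X$ \cite[Theorem 1.1]{F}. Taking the $k$-jet at $0$ is a holomorphic submersion on this manifold, and the $z^me_i$ are tangent to its fiber. This provides $F_\tau$, with constant $k$-jet.

For $\alpha$ as in (c), the function $\alpha(F_\tau')$ depends smoothly on $\tau$ in $L^{p/2}$. Thus $T$, $A$ and $I$ are finite and smooth along the family. Write $\xi_i=z^me_i$. Since $\alpha$ is closed, at $\tau=0$ we have
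\begin{equation}\label{eq:closed}
 \partial_{\tau_i}\alpha(F'_\tau)=\partial_z\,\alpha(\xi_i,\overline{f'}),\qquad
 \partial_{\tau_i}\partial_{\bar\tau_i}\alpha(F'_\tau)=\alpha(\xi_i)_{z\bar z},
\end{equation}
where $\alpha(\cdot,\cdot)$ is the associated sesquilinear form. As $\xi_i(0)=0$, Jensen's formula gives (c).

Put $E=\varepsilon(A+I)(F_\tau)$. By \eqref{eq:epsA}, part (b) follows once we show that
\begin{equation}\label{eq:pen}
 \Delta(A+I)(F_\tau)\le C(1+A(f)),\qquad C=C(\omega,\gamma,k).
\end{equation}

We first treat $A$. If $e$ is a constant unit combination of the $e_i$, then $(\log|e|^2_\gamma)_{z\bar z}\ge-C|f'|^2_\omega$ and $|e|_\gamma=1$ on $\partial\D$. So $\log|e|_\gamma^2\le CG_f$. In the same way $\log|e_1\wedge\dots\wedge e_n|_\gamma^2\ge-CG_f$. Hence all eigenvalues of the $\gamma$-Gram matrix of the frame are at least $e^{-CG_f}$. With $b=\tr_\gamma\omega$ and $s=\sum|\xi_i|_\omega^2$, this gives $s\ge|z|^{2m}e^{-CG_f}\,b\circ f$, with equality on $\partial\D$. Both $M_rG_f$ and $M_1(b\circ f)-M_r(b\circ f)$ are at most $CA(f)\log r^{-2}$. By \eqref{eq:closed},
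\[
 \Delta A(F_\tau)=\int_\D s_{z\bar z}\,dA=\lim_{r\uparrow1}\frac{M_1s-M_rs}{\log r^{-2}}\le C(1+A(f)).
\]

To treat $I$, let $a_i=\omega(\xi_i,\overline{f'})$, and let $q_i\in W_0^{1,2}(\D)$ solve $(q_i)_{z\bar z}=-(a_i)_z$. Integration by parts gives $\|(q_i)_{\bar z}\|_{L^2}\le\|a_i\|_{L^2}$. Let $\hat s$ be the harmonic extension of $s|_{\partial\D}$. By \eqref{eq:closed} and the symmetry of $G$,
\begin{align*}
 \tfrac12\Delta I(F_\tau)&=\int_\D G_f\,s_{z\bar z}\,dA+\sum_i\int_\D|(q_i)_{\bar z}|^2dA\\
 &\le\int_\D(\hat s-s)|f'|^2_\omega\,dA+\int_\D s\,|f'|^2_\omega\,dA\ \le\ A(f)\max_Xb .
\end{align*}
This proves \eqref{eq:pen}.
\end{proof}

For a disc $f$ with center $y=f(0)$ and $u(y)>-\infty$, put
\[
 U_r(f)=T_f(\beta,r)+M_r(u\circ f)-u(y),\qquad S(f)=\lim_{r\uparrow1}U_r(f).
\]
If $\nu$ is the positive measure $(\beta(f')+(u\circ f)_{z\bar z})\,dA$, then
\begin{equation}\label{eq:U}
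 U_r(f)=\int_\D\log^+\frac{r^2}{|\zeta|^2}\,d\nu(\zeta).
\end{equation}
So $U_r(f)$ is nonnegative, increasing, and convex in $\log r$. Given a pair $(\varphi,\gamma)=(\varphi_j,\gamma_j)$ from Lemma~\ref{le:MA}, put, for $f$ of finite area,
\[
 P(f)=T_f(\beta+dd^c\varphi,1)+\varphi(y)-u(y).
\]
Since $\varphi\ge u$, we have $P\ge S\ge0$. If $f$ is holomorphic near $\overline\D$, then $P(f)\to S(f)$ as $j\to\infty$. The functional $P$ is continuous along locally uniformly convergent sequences of bounded area, and $P(f(r\,\cdot))=P(f)+O(1-r)$.

Suppose now that $f$, $e_i$ and $F_\tau$ come from Lemma~\ref{le:var} with this $\gamma$, and put $J=|e_1\wedge\dots\wedge e_n|_\omega^2$. Then
\begin{equation}\label{eq:two}
 \Delta P(F_\tau)\le n,\qquad M_r(u\circ f+\log J)\ge U_r(f)-P(f)\quad(0\le r<1).
\end{equation}
The first inequality follows from Lemmas~\ref{le:MA}(b) and \ref{le:var}(c). The second is Jensen's formula, because $(\log J)_{z\bar z}=\theta(f')\le\beta(f')$ and $\log J=-\varphi\circ f$ on $\partial\D$.

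\begin{lemma}\label{le:crit}
Let $x=f_0(0)$ satisfy $\kappa(x)>0$. Suppose that, for some $t$ and some constant $L$, we have $\sup_Xu-u(x)\le L$ and
\[
 T_f(\kappa\omega,\tfrac12)\le L\,(1+S(f))\qquad\text{for all }f\in\cD(f_0).
\]
Then $\sup_Xu\ge-C$, where $C$ depends on $\omega,k,\kappa,f_0$ and $L$, but not on $t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:crit}]
Take coordinates $\zeta$ centered at $x$ with $\kappa>0$ on $|\zeta|\le3$. Let $\chi$ be a cutoff function supported in $|\zeta|<3$ and equal to $1$ on $|\zeta|\le2$. For $f\in\cD(f_0)$ write $f(z)=p(z)+c(f)z^m+\cdots$ with $\deg p\le k$. There is an $r_0\le\frac12$, independent of $f$, such that $|p|\le1$ on $|z|\le r_0$. On this disc the function
\[
 s=\chi(f)\log|f-p|^2-m\log|z|^2
\]
satisfies $s_{z\bar z}\ge-C(1+\kappa(f)|f'|^2_\omega)$ and $s(0)=\log|c(f)|^2$, provided $c(f)\ne0$. It is bounded above on $|z|=r_0$. Jensen's formula and the hypothesis give
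\begin{equation}\label{eq:coef}
 \log(1+|c(f)|^2)\le C_2\,(1+P(f)).
\end{equation}
Hence $\Psi=(C_2+1)P-\log(1+|c|^2)$ satisfies $\Psi\ge P-C_2$, and is admissible.

Since $S(f_0)\le T_{f_0}(\beta,1)+L$, we can choose $j$ with $P(f_0)\le C$. Apply Lemma~\ref{le:var} with $\eta=1$. By part (a) and \eqref{eq:coef}, both $P(f)$ and $|c(f)|$ are at most $C$. The vector $c(F_\tau)$ is holomorphic in $\tau$, with derivatives $e_i(0)$ at $0$. So part (b) and \eqref{eq:two} give
\[
 \frac{\sum_i|e_i(0)|^2}{(1+|c(f)|^2)^2}\le\Delta\log(1+|c(F_\tau)|^2)\le(C_2+1)n+1 .
\]
Thus $J(0)\le C$. Now \eqref{eq:two} with $r=0$ yields $u(x)\ge-P(f)-\log J(0)\ge-C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:neg}]
Let $h$ have negative jet curvature, and take $t_i\downarrow t_0$. By \eqref{eq:L1} and Fatou's lemma, $\liminf_i(\sup u_{t_i}-u_{t_i}(x))<\infty$ for almost every $x$. By Lemma~\ref{le:jet}(b), one such $x$ is the center of a disc $f_0$ as above with $N_{f_0}(0)>0$. Let $f\in\cD(f_0)$. Then $N_f(0)\ge\frac14N_{f_0}(0)$. Since $\kappa$ is a positive constant, the Ahlfors--Schwarz lemma \cite[\S3]{D1} gives $N_f\le C$ on $|z|\le\frac12$. By Lemma~\ref{le:jet}(c),
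\begin{equation}\label{eq:jensen}
 T_f(\kappa\omega,\tfrac12)\le M_{1/2}\log N_f-\log N_f(0),
\end{equation}
and the right side is bounded. Lemma~\ref{le:crit} now bounds $\sup u_{t_i}$ from below along a subsequence. By \eqref{eq:collapse}, $X$ is of general type.

The other implication is Demailly's. A K\"ahler manifold of general type is projective, by Moishezon's theorem. By \cite{D2}, for large $k$ it has a nonzero $k$-jet differential vanishing on an ample divisor. Such differentials of bounded weight form a finite-dimensional representation of the unipotent group of reparametrizations tangent to the identity, so one of them is invariant. Since $\cO_{X_k}(1)$ is big relative to $X$ \cite[\S6]{D1}, it is therefore big. A K\"ahler current in its first Chern class gives the required metric.
\end{proof}

\section{Quasi-negative jet curvature}\label{se:quasi}

We say that $h$ has \emph{quasi-negative jet curvature} if \eqref{eq:curv} holds with a continuous $\kappa\ge0$ that is positive at some point of $X$. The Ahlfors--Schwarz lemma is no longer available, since a disc may spend almost all of its time where $\kappa=0$.

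\begin{theorem}\label{th:quasi}
Let $X$ be a compact K\"ahler manifold with a $k$-jet metric of quasi-negative jet curvature. Then $X$ is of general type.

More generally, the conclusion holds if $X$ carries any rule $f\mapsto N_f\ge0$ with properties \textup{(a)--(c)} of Lemma~\ref{le:jet}, for a continuous function $\kappa\ge0$ that is not identically zero.
\end{theorem}

We may assume $\kappa\le\frac12$. Two further lemmas are needed.

\begin{lemma}\label{le:growth}
Every nonconstant disc satisfies $N_f(0)\le C\,(1+T_f(\omega,1))^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:growth}]
The area of $f$ on $|z|<\frac12$ is at most $T=T_f(\omega,1)$. Cut $\frac14<|z|<\frac12$ into $\lfloor T/\varepsilon_0\rfloor+1$ annuli of equal width. One of them has area at most $\varepsilon_0$. By $\varepsilon$-regularity and property (a), $N_f\le C(1+T)^2$ on its middle circle, away from the zeros of $f'$. The lemma follows because $N_f$ is subharmonic.
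\end{proof}

The lower bound for $a$ in the next lemma is the compactness step of \cite{DT,WY}.

\begin{lemma}\label{le:v}
There are constants $a_0,C_0>0$, independent of $t$, with the following property. For each $t$ there are a number $a\in[a_0,\frac12]$ and a $\beta$-plurisubharmonic function $v$ such that
\[
 (\beta+dd^cv)^n=Qe^u\omega^n,\qquad Q=\frac{1-\kappa}{1-a},\qquad u-C_0\le v\le u+C_0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:v}]
Let $a=\int\kappa e^u\omega^n/\int e^u\omega^n$. By \eqref{eq:L1} and Jensen's inequality, $\int\kappa e^{u-\sup u}\omega^n$ has a positive lower bound. Hence $a\ge a_0$, and the densities $e^u/\vol(\beta)$ and $Qe^u/\vol(\beta)$ are uniformly bounded. The measure $Qe^u\omega^n$ has mass $\vol(\beta)$, so \cite[Theorems A and B]{BEGZ} give a solution $v$ with minimal singularities. Normalize it by $\sup v=\sup u$.

We use the uniform estimate in big classes \cite[\S1]{DGG}. It states that a solution with supremum $0$ differs from the largest nonpositive $\beta$-plurisubharmonic function by a bounded amount. The bound depends only on $n$, on an $L^2$ bound for the density divided by $\vol(\beta)$, and on the constants in the exponential integrability of $\beta$-plurisubharmonic functions. The last constants are uniform because $\beta\le C\omega$. Applying the estimate to $u-\sup u$ and $v-\sup v$ gives $C_0$.
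\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quasi}]
Take $t_i\downarrow t_0$. For each $t=t_i$ choose $\psi\le u$ such that $\beta+dd^c\psi$ is a K\"ahler current. As in the proof of Theorem~\ref{th:neg}, after passing to a subsequence we find a disc $f_*$, holomorphic near $\overline\D$, with $f_*'(0)\ne0$ and $N_{f_*}(0)>0$, whose center $x$ satisfies
\[
 \kappa(x)>0,\qquad \sup_Xu-u(x)\le C,\qquad \psi(x)>-\infty\qquad\text{for all } t=t_i.
\]
Put $w=\varepsilon(u-\psi)\ge0$, with $w=+\infty$ on $\{\psi=-\infty\}$. Here $\varepsilon=\varepsilon_t\in(0,1)$ is chosen so that $w(x)\le1$. We have $\beta+dd^c((1-\varepsilon)u+\varepsilon\psi)\ge c_t\omega$ for some $c_t>0$. By Jensen's formula, every disc with $w(f(0))<\infty$ therefore satisfies
\begin{equation}\label{eq:w}
 M_r(w\circ f)+c_t\,T_f(\omega,r)\le U_r(f)+w(f(0)).
\end{equation}
Define
\[
 \Lambda=\Lambda_t=\sup\big\{\log N_f(0)-S(f)-w(f(0))\big\},
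\]
the supremum being over discs with $f'(0)\ne0$ and $S(f)+w(f(0))<\infty$. It is finite by \eqref{eq:w} and Lemma~\ref{le:growth}.

For such a disc $f$, let $f^z$ be its composition with an automorphism of $\D$ sending $0$ to $z$. Set
\[
 R_f(z)=\Lambda+S(f^z)+w(f(z))-2\log(1-|z|^2).
\]
By the definition of $\Lambda$, outside a polar subset of $\D$,
\begin{equation}\label{eq:R1}
 R_f\ge\max\{\Lambda,\log N_f\}.
\end{equation}
By \eqref{eq:U}, $S(f^z)=\int G(z,\zeta)\,d\nu(\zeta)$, whose mean over $|z|=r$ is $S(f)-U_r(f)$. Together with \eqref{eq:w}, this gives
\begin{equation}\label{eq:R2}
 M_rR_f\le\Lambda+S(f)+w(f(0))-2\log(1-r^2).
\end{equation}

\smallskip
\noindent\textbf{Claim.} \emph{$\Lambda_t$ is bounded above independently of $t$.}
\smallskip

Assume the claim. By \eqref{eq:jensen}, \eqref{eq:R1} and \eqref{eq:R2}, we have $T_f(\kappa\omega,\frac12)\le C+S(f)$ for all $f\in\cD(f_*)$. Lemma~\ref{le:crit} bounds $\sup u_{t_i}$ from below, and the theorem follows from \eqref{eq:collapse}.

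To prove the claim, we deform a disc that nearly attains $\Lambda$ until a definite part of it lies where $\kappa>0$. All constants below are independent of $t$.

\smallskip
\noindent\emph{The initial disc.} Choose $f_1$ attaining $\Lambda$ to within $1$, and put $f_0(z)=f_1(z/2)$ and $y=f_0(0)$. Testing $\Lambda$ on $f_0$ gives $S(f_1)-U_{1/2}(f_1)\le1+\log4$. By convexity in $\log r$,
\begin{equation}\label{eq:slope}
 S(f_0)-U_r(f_0)\le4\log(1/r).
\end{equation}
Every $f\in\cD(f_0)$ has $N_f(0)\ge\frac1{16}N_{f_1}(0)$. Hence
\begin{equation}\label{eq:near}
 \log N_f(0)\ge\Lambda+S(f_0)+w(y)-4,\qquad P(f)\ge S(f)\ge S(f_0)-4,
\end{equation}
where the last inequality follows from the first and the definition of $\Lambda$.

\smallskip
\noindent\emph{The functional.} Put $\delta=a_0/(28mn)$, and let $0<\sigma\le\frac14$ be a constant to be fixed. Write $\av{\,\cdot\,}$ for the average of $M_r(\cdot)$ over $1-2\sigma\le r\le1-\sigma$. Let $\bar U(f)$ be the average of $U_r(f)$ over the same interval. With $v$ from Lemma~\ref{le:v}, define on $\cD(f_0)$
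\[
 \bar W=\bar U+\av{(v-u)\circ f},\qquad g=P-\bar U\ge0,
\]
\[
 \Psi=P-\bar W+\delta\log(g+\sigma)+\delta P .
\]
Thus $\bar W+u(y)$ is the average of $T_f(\beta,r)+M_r(v\circ f)$. The functional $\Psi$ is bounded below, since $|\bar W-\bar U|\le C_0$. Both $\bar U$ and $\bar W$ are upper semicontinuous, by Fatou's lemma. Both change by $O(1-r)$ under dilation, by convexity in $\log r$. So $\Psi$ is admissible.

Choose $j$ so large that $P(f_0)\le S(f_0)+\sigma$. On our interval $\log(1/r)\le3\sigma$, so \eqref{eq:slope} gives $g(f_0)\le13\sigma$. Apply Lemma~\ref{le:var} with $\eta=a_0/4$, and from now on write $g=g(f)$ for the resulting disc $f$. Part (a) gives
\[
 \delta\log\frac{g+\sigma}{14\sigma}+\delta\big(P(f)-P(f_0)\big)\le2C_0+5 .
\]
Each term on the left is bounded below, the second by \eqref{eq:near}. Therefore
\begin{equation}\label{eq:gap}
 g\le C_3\sigma,\qquad S(f)\le P(f)\le S(f_0)+C_3,
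\end{equation}
with $C_3$ independent of both $t$ and $\sigma$. We fix $\sigma$ so that $(C_3+6mn)\sigma\le a_0/4$.

\smallskip
\noindent\emph{The second variation.} Put $q=|z|^{2m}(e^{u\circ f}J)^{1/n}$. By \eqref{eq:two},
\[
 n\av{\log q}\ge-\ell,\qquad\text{where }\ \ell=g+6mn\sigma .
\]
For $1-2\sigma\le|z|\le1-\sigma$, the maps $\tau\mapsto F_\tau(z)$ are biholomorphic on a common neighborhood of $0$. Apply Lemma~\ref{le:MA}(a) to each of them and average in $z$. Fatou's lemma applies, because $u$ and $v$ are quasi-plurisubharmonic and so the quotients defining $\Dl$ are uniformly bounded below. The terms containing $\beta$ are supplied by Lemma~\ref{le:var}(c). Using $e^s\ge1+s$ and $\log Q\ge a_0-2\kappa$, we obtain
\begin{align*}
 \Dl\,\bar U(F_\tau)&\ge n\av{q}\ge n-\ell,\\
 \Dl\,\bar W(F_\tau)&\ge n\av{(Q\circ f)^{1/n}q}\ge n-\ell+a_0-2\av{\kappa\circ f}.
\end{align*}
Let $b=\delta/(g+\sigma)$. The logarithm lies below its tangent line, so by Lemma~\ref{le:var}(b) the function
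\[
 \big(\bar W+b\,\bar U-(1+b+\delta)P\big)(F_\tau)-E(\tau)
\]
has a maximum at $\tau=0$. Take $\Dl$, and use $\Delta P\le n$ and $b\ell\le6mn\delta$. This gives
\[
 a_0-2\av{\kappa\circ f}\le(1+b)\ell+n\delta+\eta\le\ell+7mn\delta+\eta\le\tfrac34a_0 .
\]
In other words,
\begin{equation}\label{eq:visit}
 \av{\kappa\circ f}\ge a_0/8 .
\end{equation}

\smallskip
\noindent\emph{The bound for $\Lambda$.} By \eqref{eq:R2}, \eqref{eq:near} and \eqref{eq:gap}, for $0<r\le1-\sigma/2$ we have
\begin{equation}\label{eq:pinch}
 \log N_f(0)\le M_r\log N_f\le M_rR_f\le\log N_f(0)+C .
\end{equation}
This has two consequences. First, Jensen's formula at $r=1-\sigma/2$ and property (c) give
\[
 \av{(\kappa\circ f)\,N_f}\le C .
\]
Second, by \eqref{eq:R1}, $\av{(\Lambda-\log N_f)^+}\le\av{R_f-\log N_f}\le C$. By Chebyshev's inequality there is a constant $C_4$ such that the set $\{\log N_f<\Lambda-C_4\}$ has measure at most $a_0/16$ for the average $\av{\,\cdot\,}$. Combining this with \eqref{eq:visit} yields
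\[
 \frac{a_0}{16}\,e^{\Lambda-C_4}\le\av{(\kappa\circ f)\,N_f}\le C .
\]
This proves the claim, and with it Theorem~\ref{th:quasi}.
\end{proof}

By a \emph{Finsler metric} we mean a continuous function $\|\cdot\|$ on $T_X$, positive off the zero section, with $\|\lambda\xi\|=|\lambda|\,\|\xi\|$ for $\lambda\in\C$. No convexity is assumed. Its holomorphic curvature is \emph{quasi-negative} if there is a continuous $\kappa\ge0$ on $X$, not identically zero, such that
\[
 (\log\|f'\|^2)_{z\bar z}\ge\kappa(f)\,\|f'\|^2
\]
as distributions, for every nonconstant holomorphic disc $f$. For a Hermitian metric, or a smooth strongly pseudoconvex Finsler metric, this says that the holomorphic sectional curvature is nonpositive everywhere and negative in all directions at one point. The next result extends the ampleness theorems of \cite{DT,WY,W}. Its statement on subvarieties is due to Guenancia \cite{Gu} for K\"ahler metrics.

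\begin{coro}\label{co:fins}
Let $X$ be a compact complex manifold that is K\"ahler, or more generally bimeromorphic to a K\"ahler manifold. If $X$ has a Finsler metric of quasi-negative holomorphic curvature, then $X$ is projective and $K_X$ is ample. Moreover, every irreducible subvariety of positive dimension that meets $\{\kappa>0\}$ is of general type.
\end{coro}

\begin{proof}[Proof of Corollary~\ref{co:fins}]
Such a subvariety lies in Fujiki's class, so it has a resolution $\mu:Y\to X$ with $Y$ compact K\"ahler. For curves in $Y$ put $N_f=\|(\mu\circ f)'\|^2$. Properties (a)--(c) hold with $k=1$, if $\kappa$ is replaced by a small bump function supported where $\mu$ is an immersion and $\kappa\circ\mu>0$. By Theorem~\ref{th:quasi}, $Y$ is of general type. In particular, so is $X$.

There is no rational curve $f:\mathbb P^1\to X$, since $\log\|f'\|$ would be subharmonic on $\C$ and tend to $-\infty$ at infinity. A Moishezon manifold without rational curves is projective \cite[Corollary 1.4.6]{BCHM}. A projective manifold of general type without rational curves has ample canonical bundle \cite[Lemma 2.1]{DT}.
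\end{proof}

\begin{remark}
The curved metric is unrelated to $\omega$, but the existence of a K\"ahler form is used in an essential way, notably in \eqref{eq:closed}. Yang--Zheng \cite[Conjecture 1.1]{YZ} predict that quasi-negative holomorphic sectional curvature makes $K_X$ ample on every compact Hermitian manifold. The strictly negative case is proved in \cite{QT}. Our argument does not settle the quasi-negative case outside Fujiki's class.
\end{remark}

\end{document}
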